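\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nt}[1]{\|#1\|_{\T}}

\begin{document}
\title[Almost periodic operators with power-law amplitudes]{The sharp power law for purely absolutely continuous spectrum of Schr\"odinger operators with infinitely many frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger operator on $\ell^2(\Z)$ with the almost periodic potential $\lambda\sum_{j\ge1}j^{-p}\cos2\pi(\theta_j+n\alpha_j)$, $p>1$. For almost every sequence of frequencies, we prove that the spectrum is purely absolutely continuous at small coupling if and only if $p>2$. For $1<p\le2$, absolutely continuous and singular spectrum coexist at every small nonzero coupling. Both statements hold for all phases. More generally, we extend Eliasson's theorem to potentials on the infinite-dimensional torus with Fourier coefficients in a weighted $\ell^s$ space, $s<1/2$, and the Dinaburg--Sinai theorem to $s<1$. The main tool is a quantitative almost reducibility theorem in which the non-resonance conditions are chosen during the iteration.
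\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the almost periodic Schr\"odinger operators on $\ell^2(\Z)$ given by
\begin{equation}\label{op}
(H_\theta u)_n=u_{n+1}+u_{n-1}+\lambda V(\theta+n\alpha)u_n .
\end{equation}
The phase $\theta$ and the frequency $\alpha$ lie in $\T^\infty=(\R/\Z)^{\N}$, which carries the product topology and the Haar measure. The numbers $1,\alpha_1,\alpha_2,\dots$ are taken rationally independent, as is the case for almost every $\alpha$. Let $\Gamma$ be the group of finitely supported integer sequences, and let $|k|=\sum_j|k_j|$. For $0<s<1$, we write $\mathcal A_s$ for the class of real functions $V(\theta)=\sum_{k\in\Gamma}\widehat V(k)e^{2\pi i\ip k\theta}$ such that
\begin{equation}\label{class}
\sum_{k\in\Gamma}|\widehat V(k)|^se^{h|k|}<\infty\quad\text{for some }h>0.
\end{equation}
The weight in \eqref{class} treats all the variables $\theta_j$ alike.

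\smallskip\noindent
{\bf Example 1.} A real analytic function of finitely many variables is in every $\mathcal A_s$. Then \eqref{op} is quasi-periodic.

\noindent
{\bf Example 2.} If $|\widehat V(k)|\le C\exp(-c\sum_jj^b|k_j|)$ with $b,c>0$, then $V$ is in every $\mathcal A_s$. This is the usual notion of analyticity on $\T^\infty$ \cite{MP}.

\noindent
{\bf Example 3.} If $\sum|a_j|^s<\infty$ and the real analytic functions $v_j$ are uniformly bounded on a common strip, then $\sum_ja_jv_j(\theta_j)\in\mathcal A_s$.

\noindent
{\bf Example 4.} The series
\begin{equation}\label{model}
V_p(\theta)=\sum_{j\ge1}j^{-p}\cos2\pi\theta_j
\end{equation}
defines a continuous function exactly when $p>1$. It is in $\mathcal A_s$ exactly when $s>1/p$.

\smallskip
A weak analytic quasi-periodic potential with Diophantine frequencies leaves the spectrum purely absolutely continuous. A weak i.i.d.\ potential destroys all absolutely continuous spectrum. It is a basic problem to determine how fast the amplitudes of infinitely many independent oscillations must decay for the first behavior to survive. We solve this problem on the scale of power laws.

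\subsection{Absolutely continuous spectrum}
For finitely many Diophantine frequencies and small analytic potentials, Dinaburg and Sinai \cite{DS} found absolutely continuous spectrum, and Eliasson \cite{El} proved that there is no other spectrum, for any phase. With one frequency the smallness condition is non-perturbative, by Avila and Jitomirskaya \cite{AJ}. Eliasson's theorem also holds for finitely smooth potentials \cite{Cai}. Recently Wang and You \cite{WY} proved it for one-frequency potentials whose Fourier coefficients decay exponentially in a length function with balls of stretched exponential growth. Some condition beyond continuity is needed, by Avila and Damanik \cite{AD}.

KAM theory with infinitely many frequencies goes back to Fr\"ohlich--Spencer--Wayne \cite{FSW} and P\"oschel \cite{Po}. Bourgain \cite{Bo} introduced the Diophantine condition that is now standard. Under it, Montalto and Procesi \cite{MP} proved reducibility of time-dependent Schr\"odinger equations in the class of Example 2. For stationary almost periodic operators with analytic coefficients, see \cite{LWZ,WYZ}. For full-dimensional tori of Hamiltonian systems, the decay has been lowered to $\exp(-(\log j)^b)$ with $b>2$ \cite{Cong,CDZZ}, which is still faster than every power. The question of power-law decay was posed in that setting by Kuksin \cite[Problem 7.1]{Ku}. Tong and Li \cite{TL} recently showed that, for the nonlinear Schr\"odinger equation, Bourgain's condition alone does not guarantee persistence of such tori.

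For the corresponding spectral question, we know of no earlier result giving any absolutely continuous spectrum for \eqref{model}, for any $p$ and a positive measure set of frequencies. The following theorem covers every $p>1$.

\begin{Theorem}\label{main}
Let $V=V_p$ with $p>1$. For almost every $\alpha$ there is $\lambda_0=\lambda_0(p,\alpha)>0$ such that the following hold for every $\theta\in\T^\infty$.
\begin{enumerate}
\item If $p>2$ and $|\lambda|\le\lambda_0$, the spectrum of $H_\theta$ is purely absolutely continuous.
\item If $1<p\le2$ and $|\lambda|\le\lambda_0$, then $H_\theta$ has some absolutely continuous spectrum.
\item If $1<p\le2$ and $\lambda\ne0$, the Lyapunov exponent is positive in a neighborhood of the top of the spectrum. The spectrum of $H_\theta$ in this neighborhood is nonempty and purely singular.
\end{enumerate}
\end{Theorem}

The first two statements do not use the special form of $V_p$. Let $N$ denote the integrated density of states.

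\begin{Theorem}\label{general}
Let $V\in\mathcal A_s$ with $0<s<1$. For almost every $\alpha$ there is $\lambda_0=\lambda_0(V,\alpha)>0$ such that, for $|\lambda|\le\lambda_0$:
\begin{enumerate}
\item If $s<1/2$, then $N$ is absolutely continuous, and $H_\theta$ has purely absolutely continuous spectrum for every $\theta$.
\item For any $s<1$, every $H_\theta$ has some absolutely continuous spectrum. The mass of the absolutely continuous part of $dN$ tends to $1$ as $\lambda\to0$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Since $V_2\in\mathcal A_s$ for all $s>1/2$, the exponent $1/2$ in Theorem \ref{general} cannot be increased. We do not decide the endpoint class $\mathcal A_{1/2}$.
\end{Remark}
\begin{Remark}
The full measure set of frequencies depends on $V$, and we give no arithmetic description of it. We do not determine the type of the singular spectrum in Theorem \ref{main}(3). We make no claim about the nonlinear problem of \cite{Ku}.
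\end{Remark}
\begin{Remark}
The singular spectrum comes from frequencies $\alpha_j$ that are very close to an integer. That a slow oscillation can make the Lyapunov exponent positive is known from adiabatic quasi-periodic operators; see Fedotov and Klopp \cite{FK}. For $p\le2$, almost every $\alpha$ has components that are slow enough for any given $\lambda\neq0$.
\end{Remark}

\subsection{Almost reducibility of almost periodic cocycles}
The equation $H_\theta u=Eu$ corresponds to the cocycle over $\theta\mapsto\theta+\alpha$ generated by
$$
S_E(\theta)=\begin{pmatrix}E-\lambda V(\theta)&-1\\1&0\end{pmatrix}.
$$
We write $(B\cdot S)(\theta)=B(\theta+\alpha)S(\theta)B(\theta)^{-1}$. We say that $S$ is \emph{reducible to a rotation} if $B\cdot S$ is a constant rotation for some continuous $B:\T^\infty\to PSL(2,\R)$. It is \emph{almost reducible to rotations} if $B\cdot S$ can be brought arbitrarily close to a constant rotation in the uniform norm. Let $\Sigma$ be the spectrum of $H_\theta$, which does not depend on $\theta$.

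\begin{Theorem}\label{cocycle}
Let $V\in\mathcal A_s$ with $0<s<1$. The following hold for almost every $\alpha$.
\begin{enumerate}
\item If $s<1/2$ and $|\lambda|\le\lambda_0(V,\alpha)$, then $S_E$ is almost reducible to rotations for every $E\in\Sigma$, and reducible to a rotation for $dN$-almost every $E$. In particular, the Lyapunov exponent vanishes on $\Sigma$.
\item For any $s<1$, $S_E$ is reducible to a rotation outside a set of energies whose $dN$-measure tends to $0$ as $\lambda\to0$.
\end{enumerate}
\end{Theorem}

\subsection{Outline of the proofs}
For \eqref{model}, the number of Fourier modes that matter at accuracy $\e$ is a power of $1/\e$. A Diophantine condition fixed in advance then costs a fixed part of the decay exponent at every KAM step. We use no such condition. We bound the $s$-th powers of the Fourier coefficients of the error by a summable majorant which depends only on the first binary digits of the $\alpha_j$. The remaining digits are independent of this majorant. So, with high probability, only a small fraction of its mass lies on resonant modes. Fractional moments of small denominators are due to Aizenman and Molchanov \cite{AM}; in \cite{TL} they control a single normal form step.

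To treat all energies at once, the majorant must not depend on $E$. But removing a resonance, as in \cite{El}, shifts the Fourier modes by a vector that does depend on $E$. We therefore control the \emph{autocorrelation} of the off-diagonal part of the error, which is invariant under shifts. If the resolution is refined by a factor $t$ in one step, the resonant mass gains a factor $t$. Normalizing a nearly parabolic constant costs $t^{-s}$, and the next step needs a net gain of $t^s$. This gives the condition $s<1/2$.

Non-resonant terms are removed to all orders in each step. This idea is due to Hou and You \cite{HY}; for cocycles see \cite{CCYZ,GYZ}. Nearly parabolic constants are rescaled by a diagonal matrix, as in \cite{AJ,GYZ}. As in \cite{El}, the spectral conclusion needs the resonant energies to be rare compared with the size of the conjugacies. We use this to dominate all spectral measures by a single finite absolutely continuous measure.

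\section{Preliminaries}
We write $\nt x$ for the distance from $x$ to $\Z$, and we represent each $\alpha_j$ in $[0,1)$. Unless stated otherwise, $C$ denotes constants depending only on $s$.

\subsection{Cocycles and the rotation number}
After a fixed unitary change of basis, real $2\times2$ matrices take the form $\left(\begin{smallmatrix}a&z\\\bar z&\bar a\end{smallmatrix}\right)$. \emph{Entries} always refer to this form, while transposes and symmetry refer to the real form. The rotation by the angle $\pi\varphi$ is $R_\varphi=\mathrm{diag}(e^{i\pi\varphi},e^{-i\pi\varphi})$. We write $S\simeq S'$ if $S'$ is a nonzero real constant multiple of $S$.

A \emph{conjugacy of degree} $m\in\Gamma$ is a map $B'(\theta)R_{-\ip m\theta}$, where $B':\T^\infty\to GL^+(2,\R)$ is continuous and homotopic to a constant. It is defined on $(\R/2\Z)^\N$, and up to sign on $\T^\infty$. Degrees add under products. If $B\cdot S_E=\kappa R_\varphi$ with $\kappa$ constant, then $\det B(\theta+\alpha)=\kappa^2\det B(\theta)$. Hence $\kappa=\pm1$ and, by minimality, $\det B$ is constant. So $S_E$ is then reducible to a rotation.

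A continuous cocycle $S:\T^\infty\to GL^+(2,\R)$ homotopic to a constant has a fibered rotation number $\rho(S)\in\R/\Z$. It depends only on the projective action, and we normalize it by $\rho(R_\varphi)=\varphi$. It satisfies \cite{He,JM}
\begin{equation}\label{rot}
\rho(B\cdot S)=\rho(S)-\ip m\alpha,\qquad \nt{\rho(R_\varphi+f)-\varphi}\le C\|f\|_\infty
\end{equation}
for $B$ of degree $m$ and $\|f\|_\infty\le1/2$. Moreover $\rho(E):=\rho(S_E)=-N(E)\bmod1$ \cite{DeS}, and $N$ is continuous. Hence
\begin{equation}\label{push}
E\mapsto\rho(E)\ \text{ maps $dN$ to the Lebesgue measure of $\R/\Z$.}
\end{equation}

\subsection{Spectral facts}
Let $\mu_\theta$ be the sum of the spectral measures of $H_\theta$ for $\delta_0$ and $\delta_{-1}$. It has maximal spectral type, it is weakly continuous in $\theta$, and $\int\mu_\theta\,d\theta=2\,dN$. Let $L$ be the Lyapunov exponent. We use the following results; see \cite{DF} for the general theory.
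\begin{itemize}
\item[(S1)] If $E\in\Sigma$, then $S_E$ is not uniformly hyperbolic \cite{Jo}.
\item[(S2)] On a Borel set of energies at which all solutions of $H_\theta u=Eu$ are bounded, $\mu_\theta$ is equivalent to Lebesgue measure \cite{Gi,Si}. This applies when $S_E$ is reducible to a rotation.
\item[(S3)] The Thouless formula $L(z)=\int\log|z-x|\,dN(x)$ holds for all $z\in\C$.
\item[(S4)] If $L>0$ on an open set, then no $H_\theta$ has absolutely continuous spectrum there. This is the Ishii--Pastur theorem together with the phase independence proved in \cite{LS}.
\end{itemize}

\subsection{Majorants}
Fix $0<s<1$. A \emph{majorant} is a summable function $F:\Gamma\to[0,\infty)$. We set
$$
|F|_h=\sum_kF(k)e^{h|k|},\qquad\check F(k)=F(-k).
$$
\emph{Products and powers of majorants are always convolutions.} The unit $\one$ is the indicator of $\{0\}$, and $|FG|_h\le|F|_h|G|_h$. We write $F|_\Lambda$ for the majorant that equals $F$ on $\Lambda$ and vanishes elsewhere.

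For a function $f$ on $\T^\infty$, we write $f\prec F$ if $|\widehat f(k)|^s\le F(k)$ for all $k$. For a matrix function this is required of every entry. Since $(x+y)^s\le x^s+y^s$, scalar functions $f\prec F$ and $g\prec G$ satisfy
$$
f+g\prec F+G,\qquad fg\prec FG,\qquad\bar f\prec\check F,\qquad\|f\|_\infty\le|F|_0^{1/s}.
$$
For matrix functions on $(\R/2\Z)^\N$ we also use the submultiplicative quantity $\|B\|_s=(\sum_{k\in\Gamma/2}\|\widehat B(k)\|^s)^{1/s}$.

\subsection{Binary digits}
Let $x=(x_j)$ be a sequence of independent uniform variables in $[0,1)$. For $r\in\{1,\frac12,\frac14,\dots\}$, let $x^{(r)}_j=r\lfloor x_j/r\rfloor$, and let $\mathcal F_r$ be the $\sigma$-algebra generated by $x^{(r)}$. Note that $|\ip k{x-x^{(r)}}|\le|k|r$.

\begin{Lemma}\label{digits}
For $k\ne0$ and $u>0$,
$$
\mathbb P\big(\nt{\ip kx}<u\mid\mathcal F_r\big)\le\frac{4u}r,\qquad
\mathbb E\big(\nt{\ip kx}^{-s}\mid\mathcal F_r\big)\le\frac{(4/r)^s}{1-s}.
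$$
\end{Lemma}
\begin{proof}
Choose $j$ with $k_j\neq0$, and condition also on all the other coordinates. Then $\ip kx$ is uniform on an interval of length $l\ge r$. The probability is at most $2u(l+1)/l\le4u/r$. The second bound follows by integrating $\min(1,4v^{-1/s}/r)$ over $v>0$.
\end{proof}

\subsection{Normalization of constant matrices}
\begin{Lemma}\label{normal}
Let $X$ be real and traceless, and let $\tau>0$. There is $P\in SL(2,\R)$ with $\|P\|^2\le\max(1,\|X\|/\tau)$ such that $PXP^{-1}$ has norm at most $\tau$, or is skew-symmetric, or is symmetric with norm larger than $\tau$.
\end{Lemma}
\begin{proof}
We may assume $\|X\|>\tau$. After conjugation by a rotation, the real form of $X$ is $\left(\begin{smallmatrix}0&x\\y&0\end{smallmatrix}\right)$ with $|y|\le|x|=\|X\|$. Conjugation by $\mathrm{diag}(q^{-1/2},q^{1/2})$ replaces $(x,y)$ by $(x/q,qy)$. Increase $q$ from $1$ until $|x|/q=\tau$ or $|x|/q=q|y|$.
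\end{proof}

\section{Quantitative almost reducibility on the infinite-dimensional torus}

\subsection{All energies, $s<1/2$}
Let $0<s<1/2$. Define $\sigma\in(0,1/2)$ by $s(1+2\sigma)=\frac12-\sigma$, and let $\delta=\sigma/2$. Given a small $\eta_0>0$, set
$$
\eta_{\nu+1}=\eta_\nu^{1+\delta},\qquad t_\nu=\eta_\nu^\delta,\qquad
\e_\nu=\eta_\nu^{1+\sigma},\qquad d_\nu=\eta_\nu^{s(1+2\sigma)}=\eta_\nu^{1/2-\sigma}.
$$
We write $x_\nu\ll y_\nu$ if $x_\nu/y_\nu$ is at most a fixed positive power of $\eta_\nu$. Such an inequality absorbs any constant $C$ once $\eta_0$ is small. We have $d_\nu=\e_\nu^{2s}\eta_\nu^{-s}$. Since $(1+\sigma)(1+\delta)<1+2\sigma$, we also have
\begin{equation}\label{par}
d_\nu\ll\e_{\nu+1}^s,\qquad
t_\nu^{-s}\ll\Big(\frac{\e_{\nu+1}}{\e_{\nu+2}}\Big)^s\ll\frac{d_\nu}{d_{\nu+1}}=t_\nu^{-(1/2-\sigma)}.
\end{equation}

\begin{Theorem}\label{QAR}
Let $V\in\mathcal A_s$ with $s<1/2$, and let $\eta_0$ be small enough. There are $\lambda_0>0$ and a set $\Omega\subset\T^\infty$ of measure at least $1-C\sum_\nu t_\nu^{\sigma/2}$ with the following property. For $\alpha\in\Omega$ there are sets $\Delta_\nu\subset\Gamma$ with
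\begin{equation}\label{count}
\#\Delta_{\nu+1}\le C^{\nu+1}/d_\nu
\end{equation}
such that, for all $|\lambda|\le\lambda_0$ and $E\in\Sigma$, there are conjugacies $B_\nu$, $\nu\ge0$, satisfying
\begin{equation}\label{Bnu}
B_\nu\cdot S_E\simeq R_{\varphi_\nu}+\tilde f_\nu,\quad\|\tilde f_\nu\|_\infty\le C\eta_\nu,\qquad
\|B_\nu\|_s^2\le\frac{C^{\nu+1}}{\eta_\nu},\qquad\tfrac12\le\det B_\nu\le2 .
\end{equation}
Moreover, each step $\nu$ is of one of two kinds.
\begin{itemize}
\item \emph{Non-resonant:} $B_{\nu+1}=(I+Y_\nu)B_\nu$ with $\|Y_\nu\|_s\le C\eta_\nu^\sigma$.
\item \emph{Resonant:} $\nt{\rho(E)-\ip m\alpha}\le C\eta_\nu$ for some $m\in\Delta_{\nu+1}$.
\end{itemize}
\end{Theorem}

\begin{proof}
Assume $V\ne0$, and let $h$ be as in \eqref{class}. Put $h_\nu=2^{-\nu}h$, $M_\nu=t_\nu^{-\sigma}$ and $r_0=1$. Let $r_{\nu+1}$ be the largest power of $2$ not exceeding $\eta_\nu/M_\nu$. Within one step we omit the index $\nu$ and write $+$ for $\nu+1$.

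\medskip\noindent
{\bf Step 1: The majorants and the set $\Omega$.}
We construct even, $\mathcal F_{r_\nu}$-measurable majorants $K_\nu=K_\nu(\alpha)$ with
\begin{equation}\label{Kbound}
|K_\nu|_{h_\nu}\le d_\nu/2.
\end{equation}
They do not depend on $E$ or $\lambda$. Let $K_0$ be the multiple of $k\mapsto|\widehat V(k)|^s$ with $|K_0|_{h_0}=d_0/2$. Given $K=K_\nu$, set
$$
D=K+\e_+^{-s}K^2,\qquad Q=\sum_{n\ge0}(600\,\eta^{-s}D)^n,\qquad G=DQ^2 .
$$
By \eqref{par}, $|D|_{h_\nu}\le d$, $|Q|_{h_\nu}\le2$ and $|G|_{h_\nu}\le4d$. Define
$$
\Lambda=\big\{k\ne0:\ |k|>M\ \text{ or }\ \nt{\ip k{\alpha^{(r_+)}}}<3\eta\big\},\qquad
Z=G|_\Lambda,\qquad K_+=\frac d{d_+}Z .
$$
If this $K_+$ violates \eqref{Kbound}, we say that step $\nu$ \emph{fails} and redefine $K_+=0$. In both cases $K_+$ is even and $\mathcal F_{r_+}$-measurable. Since $Mr_+\le\eta$,
\begin{equation}\label{Lam}
\{k\ne0:\nt{\ip k\alpha}<2\eta\}\subset\Lambda\subset\{k\neq0:\ |k|>M\text{ or }\nt{\ip k\alpha}<4\eta\}.
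\end{equation}
The majorant $G$ is $\mathcal F_r$-measurable, so Lemma \ref{digits} gives
$$
\mathbb E\big(|Z|_{h_+}\mid\mathcal F_r\big)\le4d\,\big(16\eta/r+e^{-h_+M}\big).
$$
For $\nu\ge1$ we have $\eta/r\le2t_{\nu-1}^{1-\sigma}=2t^{(1-\sigma)/(1+\delta)}\le2t^{1-3\sigma/2}$. The resulting bound on $\eta/r$ is clear for $\nu=0$. If $\eta_0$ is small in terms of $s$ and $h$, then $e^{-h_+M}\le t$ for all $\nu$. Therefore
$$
\mathbb E|K_+|_{h_+}\le C\,d\,t^{1-3\sigma/2}\,t^{-(1/2-\sigma)}=C\,d_+\,t^{\sigma/2}.
$$
By Markov's inequality, step $\nu$ fails with probability at most $Ct_\nu^{\sigma/2}$. Let $\Omega$ be the set of $\alpha$ for which no step fails. From now on $\alpha\in\Omega$ and $E\in\Sigma$.

\medskip\noindent
{\bf Step 2: The inductive hypothesis.}
We shall arrange that $B_\nu\cdot S_E\simeq A+f$, where $A+f$ has one of the following two types at level $\nu$.
\begin{itemize}
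\item[(I)] $A=R_\varphi$, the diagonal entries of $f$ are $\prec D$, and its upper right entry is $\prec o$. Here $o$ is a majorant, which may depend on $E$ and $\lambda$, such that
\begin{equation}\label{auto}
o\,\check o\le\e^{2s}\one+\e_+^sD .
\end{equation}
\item[(II)] $A=I+X$ with $\|X\|\le\eta$, and $f\prec D$.
\end{itemize}
Summing \eqref{auto} gives $|o|_0^2\le2\e^{2s}$. So both types imply the first assertion in \eqref{Bnu}. Note also that
\begin{equation}\label{start}
\text{if $f\prec K$, then $R_\varphi+f$ has type I with $o=K$,}
\end{equation}
because $K\le D$ and $K^2\le\e_+^sD$.

To start, take $\lambda_0$ so small that $\Sigma\subset[-3,3]$. Write $\left(\begin{smallmatrix}E&-1\\1&0\end{smallmatrix}\right)=\frac E2I+X$. Let $B_0=P$ be given by Lemma \ref{normal} with $\tau=\eta_0/2$, so that $\|P\|^2\le C/\eta_0$. The conjugated constant matrix has determinant $1$, and there are three possibilities.
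\begin{itemize}
\item $\|PXP^{-1}\|\le\eta_0/2$. Then $|E|\ge1$, and we divide by $E/2$.
\item It is a rotation.
\item It is symmetric, with eigenvalues differing by more than $\eta_0$.
\end{itemize}
Decrease $\lambda_0$, depending only on $V$, $s$, $h$ and $\eta_0$. Then the remainder is $\prec K_0$ in the first two cases, which give types II and I respectively. In the third case the cocycle is uniformly hyperbolic, which (S1) excludes.

\medskip\noindent
{\bf Step 3: Removing the non-resonant modes.}
We define a projection $\mathcal P$ on matrix functions. In type II it keeps the Fourier modes with $\nt{\ip k\alpha}<\eta$. In type I it keeps the modes with
$$
\nt{\ip k\alpha}<\eta,\qquad\nt{\ip k\alpha-\varphi}<\eta,\qquad\nt{\ip k\alpha+\varphi}<\eta
$$
in the diagonal, upper right and lower left entries respectively. The next lemma is proved in the Appendix.

\begin{Lemma}\label{elim}
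There are real matrix functions $Y$ and $g=\mathcal Pg$ such that
$$
(I+Y)\cdot(A+f)=A+g,\qquad\|Y\|_s\le C\eta^\sigma .
$$
In type II, $g\prec CG$. In type I, the diagonal entries of $g$ are $\prec C(d\one+G)$, its upper right entry is $\prec C\,oQ$, and
\begin{equation}\label{auto2}
o\,\check o\,Q^2\le\e^{2s}\one+2\e_+^sG .
\end{equation}
\end{Lemma}

By \eqref{Lam}, in type II we get $g-\widehat g(0)\prec CZ$. In type I the same bound holds for the diagonal entries of $g-\widehat g(0)$. In both types, every Fourier coefficient of $g$ has norm at most $C\e$.

In type I, let $z$ be the upper right entry of $g$, and put $o_1(k)=|\widehat z(k)|^s$. If $k$ and $k+l$ both lie in the support of $o_1$, then $\nt{\ip l\alpha}<2\eta$. So \eqref{auto2} and \eqref{Lam} give
\begin{equation}\label{pair}
(o_1\check o_1)(l)=\sum_ko_1(k+l)\,o_1(k)\le C\e_+^sZ(l)\qquad(l\ne0).
\end{equation}

\medskip\noindent
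{\bf Step 4: Passing to the next level.}

\emph{Case 1: type I and $\max o_1<\e_+^s/4$.} We call this step non-resonant, and set $B_+=(I+Y)B$. Summing \eqref{pair} gives
$$
|o_1|_0^2\le\tfrac14\e_+^s|o_1|_0+C\e_+^s|Z|_0\le\tfrac14\e_+^s|o_1|_0+\tfrac18\e_+^{2s},
$$
since $|Z|_0\le d_+\ll\e_+^s$. Hence $|o_1|_0\le\e_+^s/2$. The sum of $R_\varphi$ and the mean of the diagonal part of $g$ equals $\kappa R_{\varphi_+}$ for some $\kappa\in[1/2,2]$. We divide the cocycle by $\kappa$ and take $o_+=2o_1$. The diagonal entries of the new remainder are $\prec CZ\le K_+\le D_+$. We have $(o_+\check o_+)(0)\le|o_+|_0^2\le\e_+^{2s}$. For $l\ne0$, \eqref{pair} and \eqref{par} give
$$
(o_+\check o_+)(l)\le C\e_+^sZ(l)\le\e_{\nu+2}^sK_+(l)\le\e_{\nu+2}^sD_+(l).
$$
Thus the new cocycle has type I at level $\nu+1$.

\emph{Case 2: type I and $o_1(k_*)\ge\e_+^s/4$ for some $k_*$.} By \eqref{pair},
$$
o_1(k_*+l)\le CZ(l)\qquad(l\ne0).
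$$
Conjugation by $R_{-\ip{k_*}\theta}$ multiplies the upper left entry by $e^{-i\pi\ip{k_*}\alpha}$. It multiplies the upper right entry by $e^{-i\pi\ip{k_*}\alpha}e^{-2\pi i\ip{k_*}\theta}$. Since $\nt{\varphi-\ip{k_*}\alpha}<\eta$, we obtain
\begin{equation}\label{near}
\big(R_{-\ip{k_*}\theta}(I+Y)B\big)\cdot S_E\simeq A'+g',\qquad\|A'-I\|\le C\eta,\qquad g'\prec CZ,
\end{equation}
with $A'$ constant.

\emph{Case 3: type II.} Then \eqref{near} holds with $k_*=0$ and $A'=A+\widehat g(0)$.

In Cases 2 and 3 we call the step resonant, and we finish both in the same way. After division by $\frac12\operatorname{tr}A'$, we may assume that $A'=I+X'$ with $X'$ traceless and $\|X'\|\le C\eta$. Lemma \ref{normal} with $\tau=\eta_+$ gives $P$ with $\|P\|^2\le C/t$. Set
$$
B_+=P\,R_{-\ip{k_*}\theta}(I+Y)B,\qquad X_+=PX'P^{-1}.
$$
Then $B_+\cdot S_E\simeq I+X_++f_+$, where $f_+\prec Ct^{-s}Z\le K_+$ by \eqref{par}. There are again three possibilities.
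\begin{itemize}
\item If $\|X_+\|\le\eta_+$, we have type II at level $\nu+1$.
\item If $X_+$ is skew-symmetric, then $I+X_+=\kappa R_{\varphi_+}$ with $\kappa\ge1$. By \eqref{start} we have type I, with $o_+=K_+$.
\item Otherwise $I+X_+$ is symmetric, with eigenvalues $1\pm x$ where $\eta_+<x\le C\eta$. Also $\|f_+\|_\infty\le C\eta_+^{1+2\sigma}$. In an orthonormal eigenbasis, the cocycle therefore maps the cone $|v_2|\le|v_1|$ strictly inside itself. So $S_E$ is uniformly hyperbolic, which (S1) excludes.
\end{itemize}

This completes the induction. In every case $\|B_+\|_s^2\le Ct^{-1}\|B\|_s^2$ and $\det B_+=\det(I+Y)\det B$. Since $\eta_+=t\eta$ and $\sum_\nu\eta_\nu^\sigma$ is small, \eqref{Bnu} follows.

\medskip\noindent
{\bf Step 5: Counting the degrees.}
Let $m_\nu$ be the degree of $B_\nu$. Thus $m_+=m+k_*$ in Case 2, and $m_+=m$ otherwise. At a resonant step, \eqref{near} and \eqref{rot} give $\nt{\rho(E)-\ip{m_+}\alpha}\le C\eta$. It remains to place $m_\nu$ in a small set that does not depend on $E$.

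Let $C_1$ be a constant with $o_1\le C_1\,oQ$, as in Lemma \ref{elim}. Starting from $\Delta_0=\{0\}$ and $O_0=K_0$, define
$$
\Delta_+=\Delta\cup\{n:\ C_1(OQ)(n)\ge\e_+^s/4\},\qquad
O_+=2C_1\,OQ+\sum_{n\in\Delta_+}K_+(\cdot-n).
$$
We claim that $m_\nu\in\Delta_\nu$ and that, in type I, $o_\nu\le O_\nu(\cdot+m_\nu)$. This is true for $\nu=0$. If it holds at level $\nu$, then in type I we have $o_1\le C_1(OQ)(\cdot+m)$. In Case 1 this gives $o_+\le O_+(\cdot+m_+)$. In Case 2 it gives $m+k_*\in\Delta_+$. If a resonant step ends in type I, then $o_+=K_+\le O_+(\cdot+m_+)$ because $m_+\in\Delta_+$. The claim follows.

By the definitions,
$$
\e_+^s\#\Delta_+\le\e^s\#\Delta+C|O|_0,\qquad|O_+|_0\le C|O|_0+d_+\#\Delta_+\le C|O|_0+\e_+^s\#\Delta_+ .
$$
So $|O_\nu|_0+\e_\nu^s\#\Delta_\nu\le C^\nu$. Together with $d_\nu\le\e_{\nu+1}^s$, this proves \eqref{count}.
\end{proof}

\subsection{Most energies, $s<1$}
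For $s<1$ we regard the rotation number as one more random frequency, and we never remove a resonance. The parameters in this subsection are independent of those above.

\begin{Theorem}\label{red}
Let $0<s<1$ and $h,\gamma>0$. There is $\e_0>0$ with the following property. For every even majorant $F_0$ with $|F_0|_h\le\e_0^s$, there is a set of pairs $(\rho,\alpha)\in\T\times\T^\infty$, of measure at least $1-\gamma^2$, on which the following holds. If $S=R_\varphi+f$ with $f\prec F_0$ and $\rho(S)=\rho$, then $B\cdot S\simeq R_{\varphi'}$ for some conjugacy $B$ and some $\varphi'$.
\end{Theorem}

\begin{proof}
Let $\beta=\frac{1+s}2$, $\delta=\frac{1-s}4$ and $\kappa=\frac12\delta(\beta-s)$. Thus $\beta=1-2\delta$. Put $\e_{\nu+1}=\e_\nu^{1+\delta}$, $h_\nu=2^{-\nu}h$ and $M_\nu=\e_\nu^{-\kappa}$. Let $r_\nu$ be the largest power of $2$ not exceeding $\e_\nu^\beta$, and let $\eta_\nu=4(M_\nu+1)r_{\nu+1}$. We apply Lemma \ref{digits} to $x=(\rho,\alpha)$.

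\medskip\noindent
{\bf Step 1: The majorants.}
Let $b_0(x)=\nt\rho$. For $k\ne0$, let $b_k(x)$ be the least of the three numbers $\nt{\ip k\alpha}$ and $\nt{\ip k\alpha\pm\rho}$. Suppose that $F=F_\nu$ is even and $\mathcal F_r$-measurable, with $|F|_{h_\nu}\le\e^s$. Put $\tilde b_k=b_k(x^{(r_+)})$ and
$$
\mathcal N=\{k:\ |k|\le M,\ \tilde b_k\ge\eta\},\qquad Z=F|_{\Gamma\setminus\mathcal N}.
$$
Let $G(k)=F(k)\tilde b_k^{-s}$ on $\mathcal N$, and $G=0$ elsewhere. With a constant $C_2$ fixed in Step 2, define
$$
F_+=C_2\Big(Z+F\sum_{n\ge1}(C_2G)^n\Big).
$$
If $|F_+|_{h_+}>\e_+^s$, we say that the step fails and redefine $F_+=0$. In both cases $F_+$ is even and $\mathcal F_{r_+}$-measurable.

For $|k|\le M$ we have $|\tilde b_k-b_k(x)|\le\eta/4$. Hence Lemma \ref{digits} gives
$$
\mathbb E|G|_{h_\nu}\le C(\e/r)^s\le C\e^{2\delta s},\qquad
\mathbb E|Z|_{h_+}\le C\e^s\big(\eta/r+e^{-h_+M}\big)\le C\e^{s+\beta\delta-\kappa}=C\e_+^s\e^\kappa .
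$$
Outside an event of probability $C(\e^{\delta s/2}+\e^{\kappa/2})$, we thus have $|G|_{h_\nu}\le\e^{3\delta s/2}$ and $|Z|_{h_+}\le\e_+^s\e^{\kappa/2}$. Then $|F_+|_{h_+}\le C\e_+^s(\e^{\kappa/2}+\e^{\delta s/2})\le\e_+^s$. So, for small $\e_0$, no step fails on a set of measure at least $1-\gamma^2$. Fix $x$ in this set.

\medskip\noindent
{\bf Step 2: The conjugacies.}
Suppose that $R_\varphi+f$ has rotation number $\rho$ and that $f\prec F$. By \eqref{rot} and $\beta(1+\delta)<1$, we have $\nt{\varphi-\rho}\le C\e\le\eta/4$. So $b_k(\varphi,\alpha)\ge\tilde b_k/2$ for $k\in\mathcal N$.

Let $g$ consist of the mean of the diagonal part of $f$ and of all other Fourier terms of $f$ with $k\notin\mathcal N$. Write $Y_\alpha=Y(\cdot+\alpha)$. The equation $Y_\alpha R_\varphi-R_\varphi Y=g-f$ is solved entry by entry and mode by mode. The divisors have modulus at least $4b_k(\varphi,\alpha)\ge\tilde b_k$. So there is a real solution $Y\prec G$, and
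$$
(I+Y)\cdot(R_\varphi+f)=R_\varphi+g+(Y_\alpha f-gY)(I+Y)^{-1}.
$$
The sum of $R_\varphi$ and the mean of the diagonal part of $g$ is a rotation times a number in $[1/2,2]$. Divide by this number and expand $(I+Y)^{-1}$ in its Neumann series. We get a cocycle $R_{\varphi_+}+f_+$ with $f_+\prec F_+$, if $C_2$ is a large absolute constant. Its rotation number is still $\rho$.

Since $\|Y_\nu\|_\infty\le C\e_\nu^{3\delta/2}$, the products of the $I+Y_\nu$ converge uniformly to a conjugacy $B$. Since $f_\nu\to0$ uniformly, $B\cdot S$ is a constant multiple of a constant rotation.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorems \ref{general}(1) and \ref{cocycle}(1)}
The measure of $\Omega$ in Theorem \ref{QAR} tends to $1$ as $\eta_0\to0$. So almost every $\alpha$ belongs to such a set. Fix $\alpha$, the corresponding $\eta_0$, and $|\lambda|\le\lambda_0$. By \eqref{Bnu}, the conjugacies $B_\nu/\sqrt{\det B_\nu}$ show that $S_E$ is almost reducible to rotations for every $E\in\Sigma$. In particular $L=0$ on $\Sigma$.

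\medskip\noindent
{\bf Step 1: Reducibility almost everywhere.}
Let $\mathcal K_\nu$ be the set of $E$ such that $\nt{\rho(E)-\ip m\alpha}\le C\eta_\nu$ for some $m\in\Delta_{\nu+1}$. By \eqref{push} and \eqref{count},
\begin{equation}\label{meas}
dN(\mathcal K_\nu)\le C^{\nu+1}\eta_\nu^{1/2+\sigma}.
\end{equation}
The sequence $\eta_\nu$ decays doubly exponentially, so \eqref{meas} is summable. Hence $dN$-almost every $E$ has only finitely many resonant steps. For such $E$, the $B_\nu$ converge uniformly to a conjugacy $B$, and $B\cdot S_E$ is a constant multiple of a constant rotation. By Section 2.1, $\det B$ is constant and $B\cdot S_E=R_\varphi$ for some $\varphi$. This proves Theorem \ref{cocycle}(1).

Since $\int\mu_\theta\,d\theta=2\,dN$, (S2) now shows that $\mu_\theta$ is absolutely continuous for almost every $\theta$. Hence so is $dN$. It remains to pass to every $\theta$.

\medskip\noindent
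{\bf Step 2: The supremum and the mean of $\|B\|^2$.}
Let $b$ be the sequence of Hilbert--Schmidt norms of the Fourier coefficients of $B$. H\"older's inequality gives $\|b\|_{\ell^1}\le\|b\|_{\ell^{1/2}}^{1/3}\|b\|_{\ell^2}^{2/3}$. We have $\|b\|_{\ell^2}^2=\int\|B\|_{HS}^2\ge2\det B\ge1$. Also $\|b\|_{\ell^{1/2}}\le C\|B\|_s$, since $s<1/2$. Therefore
$$
\frac{\sup_\theta\|B(\theta)\|_{HS}^2}{\int\|B(\theta)\|_{HS}^2\,d\theta}\le\frac{\|b\|^2_{\ell^1}}{\|b\|^2_{\ell^2}}\le C\|B\|_s^{2/3}.
$$
If $\nu$ is the last resonant step, then $E\in\mathcal K_\nu$ and $\|B\|_s\le C\|B_{\nu+1}\|_s$. By \eqref{Bnu}, the ratio is then at most $C^{\nu+1}\eta_{\nu+1}^{-1/3}\le C^{\nu+1}\eta_\nu^{-1/2}$. If no step is resonant, it is at most $C\eta_0^{-1/3}$. In either case it is bounded by
$$
w(E)=C\eta_0^{-1/3}+\sum_{\nu\ge0}C^{\nu+1}\eta_\nu^{-1/2}\chi_{\mathcal K_\nu}(E),
$$
and $\int w\,dN<\infty$ by \eqref{meas}.

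\medskip\noindent
{\bf Step 3: Domination of the spectral measures.}
Let $\mathcal M(\theta,E)$ be the density of the absolutely continuous part of the matrix spectral measure of $H_\theta$ for $(\delta_0,\delta_{-1})$. It is real, symmetric and nonnegative. It is jointly measurable, being a boundary value of the imaginary part of the Green matrix. By Step 1, $\int\operatorname{tr}\mathcal M(\theta,E)\,d\theta=2N'(E)$ for almost every $E$. From $\delta_1=(H_\theta-\lambda V(\theta))\delta_0-\delta_{-1}$ and translation covariance,
$$
\mathcal M(\theta+\alpha,E)=S_E(\theta)\mathcal M(\theta,E)S_E(\theta)^T\quad\text{for almost every }(\theta,E).
$$
So, for $dN$-almost every $E$, the integrable function $U(\theta)=B(\theta)\mathcal M(\theta,E)B(\theta)^T$ on $\T^\infty$ satisfies
$$
U(\theta+\alpha)=R_\varphi U(\theta)R_\varphi^T.
$$
On symmetric matrices, the map $X\mapsto R_\varphi XR_\varphi^T$ has eigenvalues $1$ and $e^{\pm2\pi i\varphi}$, and it fixes $I$. By \eqref{rot} and \eqref{push}, $\varphi\notin\ip\Gamma\alpha+\Z$ for $dN$-almost every $E$. Comparing Fourier coefficients, we find that $U$ is a constant multiple of $I$.

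Since $\det B$ is constant, $\operatorname{tr}\mathcal M(\theta,E)$ is therefore a constant multiple of $\|B(\theta)\|_{HS}^2$. Step 2 gives
$$
\operatorname{tr}\mathcal M(\theta,E)\le2w(E)N'(E)
$$
for almost every $(\theta,E)$ with $N'(E)>0$. Where $N'(E)=0$, the left side vanishes almost everywhere. Thus
\begin{equation}\label{dom}
\mu_\theta\le2w\,dN
\end{equation}
for almost every $\theta$, and hence for a dense set of $\theta$. The right side is a fixed finite measure, and $\mu_\theta$ is weakly continuous in $\theta$. Testing against nonnegative continuous functions, we obtain \eqref{dom} for every $\theta$. So every $\mu_\theta$ is absolutely continuous. \qed

\subsection{Proof of Theorems \ref{general}(2) and \ref{cocycle}(2)}
Assume $V\neq0$ and fix $\gamma\in(0,1/3)$. Apply Theorem \ref{red} to the multiple $F_0$ of $k\mapsto|\widehat V(k)|^s$ with $|F_0|_h=\e_0^s$. By Fubini's theorem, for $\alpha$ outside a set of measure $\gamma$, the excluded values of $\rho$ have measure at most $\gamma$.

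Let $N_0$ be the integrated density of states for $\lambda=0$. Then $N_0(E-\|\lambda V\|_\infty)\le N(E)\le N_0(E+\|\lambda V\|_\infty)$. So, for small $\lambda$, the energies with $\gamma\le N(E)\le1-\gamma$ lie in a compact subset of $(-2,2)$ that depends only on $\gamma$. On this set, $\left(\begin{smallmatrix}E&-1\\1&0\end{smallmatrix}\right)$ is conjugate to a rotation by a uniformly bounded matrix. For $|\lambda|\le\lambda_1(V,\gamma)$, this conjugates $S_E$ to $R_\varphi+f$ with $f\prec F_0$. By \eqref{push}, $S_E$ is then reducible to a rotation outside a set of $dN$-measure at most $3\gamma$.

Taking $\gamma=2^{-n}$ and using the Borel--Cantelli lemma in $\alpha$, we obtain Theorem \ref{cocycle}(2). By (S2), $dN$ is absolutely continuous on the set of reducible energies just found. So this set has positive Lebesgue measure, and by (S2) again every $\mu_\theta$ has a nonzero absolutely continuous part. \qed

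\subsection{Proof of Theorem \ref{main}}
Parts (1) and (2) follow from Theorem \ref{general}. We prove (3). Let $1<p\le2$. Shifting all $\theta_j$ by $1/2$, we may assume that $\lambda>0$. Put $a_j=\lambda j^{-p}\ge\lambda j^{-2}$. Here constants may depend on $p$, $\lambda$ and $\alpha$.

By the two Borel--Cantelli lemmas, almost every $\alpha$ has the following properties.
\begin{itemize}
\item[(i)] For every large integer $T$ there is $j\le T^3$ with $\nt{\alpha_j}\le T^{-2}$.
\item[(ii)] $\nt{\alpha_j}\le(j\log j\log\log j)^{-1}$ for infinitely many $j$.
\end{itemize}
Let $H_{\theta,T}$ be the restriction of $H_\theta$ to $\{1,\dots,T\}$. Let $dN_T$ be its normalized eigenvalue counting measure, averaged over $\theta$. Cutting a long box into boxes of length $T$ is a perturbation of rank two per cut. Hence
\begin{equation}\label{NT}
\sup_E|N(E)-N_T(E)|\le2/T .
\end{equation}

\medskip\noindent
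{\bf Step 1: A Wegner estimate.}
Given a large $T$, take $j$ as in (i). Suppose that $\theta_j$ lies in one of the two arcs at distance at least $2/T$ from $\{0,1/2\}$. For $1\le n\le T$, the derivatives of $a_j\cos2\pi(\theta_j+n\alpha_j)$ in $\theta_j$ then have a common sign. Their modulus is at least $a_j/T\ge\lambda T^{-7}$. So on each arc every eigenvalue of $H_{\theta,T}$ is monotone in $\theta_j$, with at least this speed. For an interval $J$ we get
$$
dN_T(J)\le8/T+2|J|T^7/\lambda .
$$
Taking $T$ of order $|J|^{-1/8}$ and using \eqref{NT}, we obtain $dN(J)\le C|J|^{1/8}$. By (S3) and a dyadic decomposition,
\begin{equation}\label{hol}
L(E+iy)-L(E)=\frac12\int\log\Big(1+\frac{y^2}{(E-x)^2}\Big)dN(x)\le Cy^{1/8}\qquad(E\in\R,\ y>0).
\end{equation}

Let $z=E+iT^{-8}$, with $|E|\le3+\|\lambda V\|_\infty$. On a fixed interval containing the supports of $dN$ and $dN_T$, the function $x\mapsto\log|z-x|$ has total variation at most $C\log T$. So \eqref{NT} and \eqref{hol} give
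\begin{equation}\label{finite}
L(E)\ge\frac1T\int\log|\det(z-H_{\theta,T})|\,d\theta-\frac{C\log T}T .
\end{equation}

\medskip\noindent
{\bf Step 2: A slow term raises the top of the spectrum.}
Now take a large $j$ as in (ii). Put $a=a_j$ and $T=\lfloor\frac1{12}j\log j\log\log j\rfloor$. Then $T\nt{\alpha_j}\le1/12$. Since $p\le2$,
\begin{equation}\label{big}
\sqrt a\,T/\log T\to\infty\quad\text{as }j\to\infty .
\end{equation}
Let $H^0_\theta$ be $H_\theta$ with the $j$-th term of the potential deleted, and let $E_0$ be the top of its spectrum. We claim that $\max\Sigma>E_0$.

Choose a unit vector $u$ with $\ip u{H^0_\theta u}\ge E_0-T^{-2}$. Let $\chi(n)$ be the $\ell^2$-normalization of $\sin\frac{\pi n}{T+1}$ on $\{1,\dots,T\}$, extended by zero, and let $\chi_m=\chi(\cdot-m)$. Then $\sum_m\chi_m(n)^2=1$ and $\sum_m\chi_m(n)\chi_m(n+1)=\cos\frac\pi{T+1}$. Hence
$$
\sum_m\|\chi_mu\|^2=1,\qquad\sum_m\ip{\chi_mu}{H_\theta^0\chi_mu}\ge E_0-CT^{-2}.
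$$
So some unit vector $v$, supported on $T$ consecutive sites, satisfies $\ip v{H^0_\theta v}\ge E_0-CT^{-2}$. The operator $H^0_\theta$ does not depend on $\theta_j$. We may therefore choose $\theta_j$ so that $\cos2\pi(\theta_j+n\alpha_j)\ge1/2$ on these sites. By \eqref{big}, $\max\Sigma\ge E_0+a/2-CT^{-2}>E_0$.

\medskip\noindent
{\bf Step 3: Positivity of $L$ above $E_0$.}
Let $E_0\le E\le3+\|\lambda V\|_\infty$. Suppose that $\nt{\theta_j-1/2}\le1/12$, an event of probability $1/6$. Then $\cos2\pi(\theta_j+n\alpha_j)\le-1/2$ for $1\le n\le T$, so $E-H_{\theta,T}\ge a/2$.

We use the Combes--Thomas argument with $\xi=\sqrt a/4$. The symmetric part of $e^{\xi n}(E-H_{\theta,T})e^{-\xi n}$ is at least $a/2-2(\cosh\xi-1)\ge a/4$. By Cramer's rule,
$$
|\det(E-H_{\theta,T})|^{-1}=|(E-H_{\theta,T})^{-1}(T,1)|\le\frac4a\,e^{-\xi(T-1)}.
$$
Moreover $|\det(z-H_{\theta,T})|\ge|\det(E-H_{\theta,T})|$. For all other $\theta$, Cramer's rule at $z$ gives $|\det(z-H_{\theta,T})|\ge\operatorname{Im}z=T^{-8}$. We insert these bounds in \eqref{finite} and use $\log(1/a)\le C\log T$. This gives
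$$
L(E)\ge\frac{\sqrt a}{24}-\frac{C\log T}T .
$$
By \eqref{big}, the right side is positive if $j$ is large enough. By Step 2, $L$ is thus positive on an open interval containing $\max\Sigma$. This interval meets the spectrum of every $H_\theta$, and by (S4) it contains no absolutely continuous spectrum. \qed

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{elim}]
Write $Y_\alpha=Y(\cdot+\alpha)$ and $\mathcal LY=Y_\alpha A-AY$. Recall that $|e^{2\pi ix}-1|\ge4\nt x$. In type I, $\mathcal L$ multiplies each Fourier coefficient of each entry by a scalar. This scalar has modulus at least $4\eta$ on the modes discarded by $\mathcal P$. In type II, $\mathcal L$ acts on the $k$-th coefficient by
$$
y\mapsto(e^{2\pi i\ip k\alpha}-1)y+e^{2\pi i\ip k\alpha}yX-Xy .
$$
On the discarded modes, the image has norm at least $2\eta\|y\|$. So in both types the operator $\mathcal Y=-\mathcal L^{-1}(1-\mathcal P)$ is well defined, with norm at most $1/\eta$ on each mode. The operators $\mathcal P$ and $\mathcal Y$ preserve real matrix functions.

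It suffices to solve
\begin{equation}\label{fix}
u=f+(\mathcal Yu)_\alpha f-(\mathcal Pu)(\mathcal Yu).
\end{equation}
Indeed, put $Y=\mathcal Yu$ and $g=\mathcal Pu$. Then $\mathcal LY=g-u$, and \eqref{fix} becomes $(I+Y_\alpha)(A+f)=(A+g)(I+Y)$.

We take $u=\sum_{n\ge1}u_n$, where $u_1=f$ and
$$
u_n=(\mathcal Yu_{n-1})_\alpha f-\sum_{i+j=n}(\mathcal Pu_i)(\mathcal Yu_j).
$$
When fully expanded, $u_n$ is a sum of $c_n$ terms. Each term contains $n$ factors $f$ and $n-1$ applications of $\mathcal Y$. The series $y=\sum c_nx^n$ solves $y=x+xy+y^2$, and its value at $x=1/8$ is less than $1$. So $c_n\le8^n$.

In type II it follows that $u_n\prec8^n(8\eta^{-s})^{n-1}D^n$. Here the factor $8$ in the bracket accounts for matrix products and for the passage between entries and norms. Hence $u\prec8DQ\le8G$.

In type I, the operators $\mathcal P$ and $\mathcal Y$ act entry by entry. So each entry of $u_n$ is majorized by the corresponding entry of
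$$
8^n\eta^{-s(n-1)}\begin{pmatrix}D&o\\\check o&D\end{pmatrix}^n .
$$
The diagonal entries of this matrix power are at most $2^n\sum_{a+2b=n}D^a(o\check o)^b$. Its upper right entry is at most $2^n\,o\sum_{a+2b=n-1}D^a(o\check o)^b$. By \eqref{auto},
$$
16\eta^{-s}D+256\eta^{-2s}o\check o\le W:=272\big(\eta^{2\sigma s}\one+\eta^{-s}D\big).
$$
Once $272\eta^{2\sigma s}\le1/2$, we have $\sum_{n\ge0}W^n\le2Q$. Therefore the upper right entry of $u$ is $\prec32\,oQ$. The diagonal entries of $u$ are majorized by
$$
\eta^s\sum_{n\ge1}W^n\le544\,(d\one+D)Q\le C(d\one+G),
$$
where we used $Q=\one+600\eta^{-s}DQ$ and $d\ll\eta^s$.

These bounds apply to the sums of the majorants of the $u_n$. So the series converges absolutely and solves \eqref{fix}. In both types $\|u\|_s\le C\e$, and hence $\|Y\|_s\le C\e/\eta=C\eta^\sigma$. The bounds on $u$ pass to $g=\mathcal Pu$.

Finally, $Q^2-\one=600\eta^{-s}DQ(Q+\one)\le1200\eta^{-s}G$. By \eqref{auto} and \eqref{par},
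$$
o\,\check o\,Q^2\le\e^{2s}Q^2+\e_+^sG\le\e^{2s}\one+(1200\,d+\e_+^s)G\le\e^{2s}\one+2\e_+^sG .
$$
This is \eqref{auto2}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).
\bibitem{AD} A. Avila and D. Damanik, Generic singular spectrum for ergodic Schr\"odinger operators, Duke Math. J. 130 (2005).
\bibitem{AJ} A. Avila and S. Jitomirskaya, Almost localization and almost reducibility, J. Eur. Math. Soc. 12 (2010).
\bibitem{Bo} J. Bourgain, On invariant tori of full dimension for 1D periodic NLS, J. Funct. Anal. 229 (2005).
\bibitem{Cai} A. Cai, The absolutely continuous spectrum of finitely differentiable quasi-periodic Schr\"odinger operators, arXiv:2103.15525.
\bibitem{CCYZ} A. Cai, C. Chavaudret, J. You and Q. Zhou, Sharp H\"older continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles, Math. Z. 291 (2019).
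\bibitem{Cong} H. Cong, The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation, Math. Ann. 390 (2024).
\bibitem{CDZZ} H. Cong, W. Ding, Z. Zhang and J. Zhao, The existence of full dimensional KAM tori for infinite dimensional Hamiltonian systems with long range interactions, arXiv:2607.10259.
\bibitem{DF} D. Damanik and J. Fillman, One-Dimensional Ergodic Schr\"odinger Operators I. General Theory, Amer. Math. Soc., 2022.
\bibitem{DeS} F. Delyon and B. Souillard, The rotation number for finite difference operators and its properties, Comm. Math. Phys. 89 (1983).
\bibitem{DS} E. Dinaburg and Ya. Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential, Funct. Anal. Appl. 9 (1975).
\bibitem{El} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).
\bibitem{FK} A. Fedotov and F. Klopp, Anderson transitions for a family of almost periodic Schr\"odinger equations in the adiabatic case, Comm. Math. Phys. 227 (2002).
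\bibitem{FSW} J. Fr\"ohlich, T. Spencer and C. E. Wayne, Localization in disordered, nonlinear dynamical systems, J. Stat. Phys. 42 (1986).
\bibitem{GYZ} L. Ge, J. You and X. Zhao, H\"older regularity of the integrated density of states for quasi-periodic long-range operators on $\ell^2(\Z^d)$, arXiv:2009.08004.
\bibitem{Gi} D. Gilbert, On subordinacy and analysis of the spectrum of Schr\"odinger operators with two singular endpoints, Proc. Roy. Soc. Edinburgh Sect. A 112 (1989).
\bibitem{He} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, Comment. Math. Helv. 58 (1983).
\bibitem{HY} X. Hou and J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, Invent. Math. 190 (2012).
\bibitem{Jo} R. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, J. Differential Equations 61 (1986).
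\bibitem{JM} R. Johnson and J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).
\bibitem{Ku} S. Kuksin, Fifteen years of KAM for PDE, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).
\bibitem{LS} Y. Last and B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Invent. Math. 135 (1999).
\bibitem{LWZ} X. Liang, H. Wang and Q. Zhou, Almost-periodic ground state of the non-self-adjoint Jacobi operator and its applications, arXiv:2203.14174.
\bibitem{MP} R. Montalto and M. Procesi, Linear Schr\"odinger equation with an almost periodic potential, SIAM J. Math. Anal. 53 (2021).
\bibitem{Po} J. P\"oschel, Small divisors with spatial structure in infinite dimensional Hamiltonian systems, Comm. Math. Phys. 127 (1990).
\bibitem{Si} B. Simon, Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schr\"odinger operators, Proc. Amer. Math. Soc. 124 (1996).
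\bibitem{TL} Z. Tong and Y. Li, Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations, arXiv:2610.22072.
\bibitem{WY} X. Wang and J. You, Admissible Fourier lengths, KAM reducibility, and spectral applications, arXiv:2609.11025.
\bibitem{WYZ} X. Wang, J. You and Q. Zhou, Isospectrum of non-self-adjoint almost-periodic Schr\"odinger operators, arXiv:2206.02400.
\end{thebibliography}
\end{document}
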